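\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\lr}{\leftrightarrow}

\title{Analyticity of the percolation density $\theta$ in a sector\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for Bernoulli bond percolation on $\Z^d$, $d\geq 11$, the percolation density extends holomorphically to a sector with apex $p_c$, in which it is $O(|z-p_c|)$. Thus its radius of analyticity at $p>p_c$ has the optimal order $p-p_c$, and $|\theta^{(k)}(p)|\leq C^k k!\,(p-p_c)^{1-k}$ for every $k\geq1$.
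\end{abstract}

\section{Introduction}

A phase transition shows itself as a failure of analyticity, so it is natural to ask whether $p_c$ is the only singularity of the percolation density $\theta(p):=\PP_p(|C_o|=\infty)$. Kesten \cite{Ke81} raised this question in 1981, in the paper where he established analyticity in the subcritical phase. Smoothness of $\theta$ above $p_c$ was proved in \cite{CCN}, and analyticity near $p=1$ in \cite{BPS}. Georgakopoulos and Panagiotis settled the planar case \cite{GP}, and then showed that $\theta$ is analytic on $(p_c,1]$ for $\Z^d$ in every dimension \cite{PG}. Analogous theorems are now available for nonamenable transitive graphs \cite{HH}, transitive graphs of polynomial growth \cite{MP}, the Gaussian free field \cite{PS} and the Ising model \cite{DG}.

These results leave open how close the complex singularities of $\theta$ can come to the supercritical interval. Let $r(p)$ be the radius of the largest disc centred at $p$ that carries a holomorphic function agreeing with $\theta$ on $[0,1]$. Since $\theta$ vanishes below $p_c$, we have $r(p)\leq p-p_c$. The proof in \cite{PG} gives a lower bound of order $N^{-d}$, where $N$ is a renormalisation scale exceeding the correlation length. That length is at most $\exp(C(p-p_c)^{-2})$ by \cite{DKT}. Even its conjectured high-dimensional value $(p-p_c)^{-1/2}$ would only lead to a radius of order $(p-p_c)^{d/2}$.

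In this paper we determine the order of $r(p)$ in high dimensions. For $d\geq11$ we prove (Theorem~\ref{main}) that
\[
c\,(p-p_c)\leq r(p)\leq p-p_c\qquad\text{for every }p\in(p_c,1],
\]
and that the extension is $O(p-p_c)$ on the disc of radius $c(p-p_c)$. This bounds all the derivatives of $\theta$, and in particular shows that $\theta$ is Lipschitz (Corollary~\ref{deriv}). The proof applies in any dimension $d\geq7$ in which certain standard mean-field estimates hold. We expect the lower bound on $r(p)$ in every dimension, but we obtain nothing unconditional for $d\leq10$.

The closest earlier work on the near-critical behaviour is due to Hutchcroft \cite{HutSlight}. On nonamenable graphs satisfying the $L^2$ boundedness condition, he proved that at $p_c+\eps$ the origin lies in a finite cluster of size at least $n$ with probability at most $Ce^{-c\eps^2n}$. Combined with Kesten's argument, this gives a disc of radius of order $\eps$. On $\Z^d$ such a bound is false for large $n$ \cite{ADS}, and the slightly supercritical regime is much less well understood; see \cite{HutSlight,GHL} for a discussion.

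\medskip
Let us describe the proof. Replacing a real parameter $x$ by $x+iy$ multiplies the probability of a prescribed state of $n$ edges by at most $e^{Cny^2}$ in modulus. To reach $|y|\approx\eps$, we must therefore expand $\theta$ in terms of events that involve $n$ edges and have probability $e^{-c\eps^2n}$. We show that finite clusters provide such events as long as they are much sparser than the infinite cluster. For denser clusters we renormalise at the scale $\xi=\eps^{-1/2}$. We prove that a box of side a large multiple of $\xi$ has one dominant cluster, except with probability $e^{-cm}$, where $m=\eps^3\xi^d$. We cannot afford to reveal all the edges of a bad box. However, only about $\eps\xi^d$ of them lie in big clusters, and revealing these costs $e^{Cm}$, which is of the right order.

As in \cite{PG}, we then apply inclusion-exclusion to the bad boxes. At our scale a good box still contains many long clusters besides the dominant one, so good boxes do not decouple the two sides of a surface. We get around this by adding artificial connections to the lattice, which are redundant in good boxes. Each term of the resulting series is small on the real line and not too large in a complex disc, and we interpolate between the two bounds. This is done in Section~\ref{sec:theta}.

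The probabilistic estimates are proved in Section~\ref{sec:tails}. They rest on a cluster repulsion inequality of Hutchcroft \cite{HutTrans}, in a form close to the one used by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. We apply it with the infinite cluster replaced by the critical cluster of a ghost field \cite{AB}. Our use of regular points follows Kozma and Nachmias \cite{KN}, and the comparison of nearby parameters on clusters of bounded size goes back to Newman \cite{New}.

\section{Preliminaries}

\subsection{Graph theory}

Distances and diameters refer to the supremum norm $|x|$ unless stated otherwise. We write $\langle x\rangle:=\max\{|x|,1\}$ and $\Lambda_r(x):=\{y:|y-x|\leq r\}$, and $\Lambda_r:=\Lambda_r(o)$, where $o$ is the origin. A set of vertices is identified with the subgraph it induces. The number of vertices of a subgraph $D$ is $|D|$, and the number of edges between disjoint sets $X$ and $Y$ is $e(X,Y)$.

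Two vertices are \emph{$*$-adjacent} if they are at distance $1$. There are at most $C^n$ $*$-connected sets of size $n$ containing $o$. We use the following fact (\cite[Lemma 2.23]{Ke86}, see also \cite{Tim}).
\begin{equation}\label{timar}
\parbox{0.85\textwidth}{If $H$ is finite and $*$-connected, then the vertices of the infinite component of $\Z^d\setminus H$ that are $*$-adjacent to $H$ form a connected set.}
\end{equation}

For a finite set $X$ and $r\leq\infty$ we define the \emph{potential}
\[
U^r_X(v):=\sum_{a\in X\cap\Lambda_r(v)}\langle a-v\rangle^{2-d}.
\]
Comparing $v$ with a nearest point of $X$ gives
\begin{equation}\label{maxp}
\sup_{v\in\Z^d}U^r_X(v)\leq 2^d\max_{a\in X}U_X^{2r}(a).
\end{equation}

\subsection{Percolation}

We refer to \cite{Gr} for the BK inequality, the uniqueness of the infinite cluster, and the standard coupling of all parameters by uniform labels. A \emph{cluster of} $H\subset\Z^d$ is a component of the graph formed by the vertices of $H$ and the open edges between them. We regard it as a subgraph, and call it a $q$-cluster when the parameter needs to be specified. The cluster of $x$ in $\Z^d$ is $C_x$. We put $\cL_n:=\{x:|C_x|\geq n\}$ and $\tau(x,y):=\PP_{p_c}(x\lr y)$.

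The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d$, unless a subscript or a comment says otherwise. For $d\geq11$ the following estimates are known. They build on the lace expansion results of \cite{HS,Hara,FH}.
\begin{enumerate}[(P1)]
\item We have $\tau(x,y)\leq C\langle x-y\rangle^{2-d}$ \cite{Hara,FH}. There is an integer $M_0$ such that $\PP_{p_c}(x\lr y\text{ in }\Lambda_{M_0r})\geq cr^{2-d}$ for all $r\geq1$ and $x,y\in\Lambda_r$ \cite{CH}.
\item For $n\geq1$ and $p\geq p_c$ we have $cn^{-1/2}\leq\PP_p(|C_o|\geq n)\leq C(n^{-1/2}+p-p_c)$ and $\theta(p)\geq c(p-p_c)$ (\cite{AB,BA} and \cite[Lemma 2.1]{HutSlight}).
\item For $0\leq\eta\leq p_c/2$ and $r\geq1$ we have $\PP_{p_c-\eta}(o\lr\partial\Lambda_r)\leq Cr^{-2}e^{-c\sqrt\eta\, r}$ \cite{KN,CHS,HMS}.
\end{enumerate}

\subsection{Analyticity}

We write $D(p,r)$ for the open disc of radius $r$ centred at $p$. If an event $E$ prescribes the states of $n$ edges, then $\PP_p(E)=p^j(1-p)^{n-j}$ for some $j$. We denote the value of this polynomial at $z\in\mathbb C$ by $\PP_z(E)$. Since $|x+iy|\leq xe^{y^2/2x^2}$ for $x>0$, we have the following second-order form of the bound used in \cite{Ke81,PG}:
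\begin{equation}\label{kesten}
|\PP_{x+iy}(E)|\leq e^{Cny^2}\,\PP_x(E)\qquad\text{for }x\in[p_c,3/4].
\end{equation}

We also need the classical two-constants theorem, which follows from the maximum principle for $\log|g|$ on the two half-discs.

\begin{lemma}\label{two}
For every $\alpha\in(0,1)$ there is $c_\alpha>0$ with the following property. Let $p$ be real and let $g$ be holomorphic on $D(p,r)$. If $|g|\leq A$ on the disc and $|g|\leq a\leq A$ on its real diameter, then $|g|\leq a^{1-\alpha}A^\alpha$ on $D(p,c_\alpha r)$.
\end{lemma}

\section{Analyticity of $\theta$ in a sector}\label{sec:theta}

\begin{theorem}\label{main}
Consider Bernoulli bond percolation on $\Z^d$, $d\geq11$. There are $c,C>0$ such that for every $p\in(p_c,1]$ the function $\theta$ extends holomorphically to $D(p,c(p-p_c))$, and $|\theta(z)|\leq C(p-p_c)$ on this disc. The same holds in every dimension $d\geq7$ in which \textup{(P1)--(P3)} hold.
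\end{theorem}

The extensions agree where the discs overlap. They therefore define a holomorphic function on the sector $\{x+iy:\ p_c<x\leq1,\ |y|<c(x-p_c)\}$.

\subsection{Setting up the renormalisation}

By the analyticity of $\theta$ on $(p_c,1]$ \cite{PG} and compactness, it suffices to consider discs centred at $p_c+4\eps$ with $\eps$ small. Put
\[
s:=\eps^{-2},\qquad \xi:=\lceil\eps^{-1/2}\rceil,\qquad m:=\eps^3\xi^d,
\]
\[
J_0:=[p_c+\eps,p_c+5\eps],\qquad J:=[p_c+3\eps,p_c+5\eps].
\]
Since $d>6$, the number $m$ grows like a positive power of $1/\eps$. All statements below are made for $\eps$ smaller than a threshold that depends only on $d$ and on the constants $\lambda,\nu,\Theta$ in force.

Let $\lambda$ be a large integer and $L:=\lambda\xi$. We partition $\Z^d$ into a grid of cubes of side $L$, which we call \emph{boxes}. For a box $Q$, let $Q^{(j)}$ be the set of vertices within distance $jL$ of $Q$. We put $M:=3M_0$.

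A connected subgraph is \emph{big} if it has diameter at least $L$ or has at least $\sqrt\lambda\, s$ vertices. The number of big clusters of a finite set $H$ is denoted by $\beta(H)$. A vertex $x$ is \emph{big} if its cluster in $\Lambda_L(x)$ is big. Note that every vertex of $\cL_{\sqrt\lambda s}$ is big.

Given $\delta>0$, we call a box $Q$ \emph{good} if
\begin{enumerate}[(i)]
\item $Q$ contains at least $2\delta\eps|Q|$ big vertices, and
\item some cluster $K_Q$ of $Q^{(M)}$ contains all but fewer than $\delta\eps|Q|$ of the big vertices of $Q^{(1)}$.
\end{enumerate}
Otherwise $Q$ is \emph{bad}. Whether $Q$ is good is determined by the big clusters of $Q^{(M)}$. If $Q$ is good then $K_Q$ meets $Q$. If $Q$ and $Q'$ are adjacent good boxes, then $K_Q$ meets $K_{Q'}$.

We now state four estimates, which are proved in Section~\ref{sec:tails}. The first two are upper bounds on the amount of big clusters.

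\begin{lemma}\label{density}
For $p\in J_0$, $1\leq n\leq s$ and every finite set $A$,
\[
\EE_p\exp\big(c|A\cap\cL_n|/n\big)\leq\exp\big(C|A|n^{-3/2}\big).
\]
\end{lemma}

\begin{lemma}\label{count}
There are constants $\gamma_\lambda$, tending to $0$ as $\lambda\to\infty$, such that $\EE_p\,t^{\beta(H)}\leq\exp(t\gamma_\lambda\eps^3|H|)$ for all $p\in J_0$, $t\geq1$ and finite $H$.
\end{lemma}

The third is our substitute for Hutchcroft's tail bound.

\begin{lemma}\label{sparse}
There are $\delta_0>0$ and an integer $b$, depending only on $d$, such that the following holds for every integer $\nu\geq1$ and $p\in J_0$. Let $\Omega,Z\subset\Z^d$ with $Z$ finite. Let $\cC$ be a collection of finite connected subgraphs of $\Omega$, each of which
\begin{itemize}
\item has at least $s$ vertices and is within graph distance $s$ of $Z$, and
\item has at most $\delta_0\eps(\nu\xi)^d$ vertices in each cube of the grid of mesh $\nu\xi$.
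\end{itemize}
Let $n_\cC(H)$ be the number of clusters of $H$ that belong to $\cC$, and let $V$ be the set of vertices in clusters of $\Omega$ that belong to $\cC$. Let $\Omega^\partial$ be the set of vertices of $\Omega$ within distance $b\nu\xi$ of $\Z^d\setminus\Omega$. Then for $u\geq s$,
\[
\PP_p\Big(|V|\geq u,\ |V\cap\Omega^\partial|\leq\tfrac14|V|\Big)\leq e^{-c_\nu\eps^2u}\Big(2^{|Z|}\eps+\sup_H\EE_p\big[2^{n_\cC(H)}-1\big]\Big),
\]
where $H$ ranges over the finite subsets of $\Omega$.
\end{lemma}

\begin{lemma}\label{good}
There are $\delta\in(0,\delta_0]$ and $\lambda$ such that, for every $p\in J$, we have $\theta(p)>\delta\eps$ and $\PP_p(Q\text{ is bad})\leq e^{-cm}$.
\end{lemma}

For the rest of this section we fix these values of $\delta$ and $\lambda$, and allow constants to depend on them. We call a subgraph \emph{sparse} if it has fewer than $\delta\eps|Q|$ vertices in every box $Q$.

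\subsection{Hubs}

Let $I$ be a finite set of boxes. Write $W_I$ for their union and $\Omega_I:=\Z^d\setminus W_I$. We form a graph $G_I$ from the graph of open edges of $\Z^d$ as follows.
\begin{itemize}
\item For each box $Q\notin I$ we add a new vertex $h_Q$, called a \emph{hub}, which we think of as located in $Q$.
\item We join the hubs of boxes that share a face.
\item For $Q\notin I$, we join $x\in Q$ to $h_Q$ if the cluster of $x$ in $\Omega_I$ has at least $\delta\eps|Q|$ vertices in $Q$.
\end{itemize}
Thus a cluster of $\Omega_I$ is joined to a hub exactly when it is not sparse. If $I'\subset I$, then $G_I$ is a subgraph of $G_{I'}$. Let $f_I$ be the indicator that $o$ lies in an infinite component of $G_I$.

For $p\in J$,
\begin{equation}\label{infinite}
\text{almost surely no infinite cluster of $\Omega_I$ is sparse.}
\end{equation}
Indeed, all the edges meeting $W_I$ are closed with positive probability, so $\Omega_I$ has at most one infinite cluster. It differs from the infinite cluster of $\Z^d$ in finitely many vertices. By the ergodic theorem its density is $\theta(p)>\delta\eps$.

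\subsection{Expanding $\theta$ as a sum over sets of bad boxes}

For a finite set $\Gamma$ of boxes define
\[
\hat f_\Gamma:=\sum_{I\subset\Gamma}(-1)^{|\Gamma\setminus I|}f_I,\qquad g_\Gamma(p):=\EE_p\big[\hat f_\Gamma\,\one\{\text{all boxes of $\Gamma$ are bad}\}\big].
\]

\begin{lemma}\label{expand}
For $p\in J$ we have $\theta(p)=\lim_{n\to\infty}\sum_{\Gamma}g_\Gamma(p)$, where $\Gamma$ ranges over the sets of boxes that meet $\Lambda_n$.
\end{lemma}

\begin{proof}
Let $I_n$ be the set of bad boxes meeting $\Lambda_n$. By inclusion-exclusion $f_{I_n}=\sum_{\Gamma\subset I_n}\hat f_\Gamma$, so the sum in the statement equals $\EE_pf_{I_n}$. If $C_o$ is infinite then $f_{I_n}=1$. It remains to show that $f_{I_n}=0$ for large $n$ when $C_o$ is finite.

Take $n$ so large that $\Lambda_n$ contains every box meeting $C_o$ and all neighbours of such boxes. Consider the finite set consisting of $C_o$ and the hubs of the good boxes $Q$ with $K_Q\subset C_o$. If a vertex $x$ is joined to the hub of a good box $Q$, then $C_x$ contains at least $\delta\eps|Q|$ big vertices of $Q$, and hence contains $K_Q$. Moreover, $K_Q$ meets $K_{Q'}$ for adjacent good boxes. So no edge of $G_{I_n}$ leaves this finite set.
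\end{proof}

The next lemma says that the terms with $\Gamma\neq\emptyset$ are very small for real $p$. Put $a_\Gamma:=\sup_{p\in J}|g_\Gamma(p)|$.

\begin{lemma}\label{real}
For every $k\geq1$ we have $\sum_{|\Gamma|=k}a_\Gamma^{1/2}\leq e^{-cmk}$.
\end{lemma}

\begin{proof}
The badness of the boxes provides the factor $e^{-cmk}$. The work lies in summing over their positions, and for this a crude second renormalisation suffices. Group the boxes into cubes of side $N:=L\lceil\eps^{-3}\rceil$, called \emph{blocks}. A block is \emph{fine} if none of its vertices $x$ has a cluster in $\Lambda_N(x)$ that is sparse and reaches $\partial\Lambda_N(x)$.

\emph{Step 1: blocks are fine with high probability.} Suppose that $x$ has such a cluster, and let $D_r$ be the cluster of $x$ in $\Lambda_r(x)$. For $N/2\leq r\leq N$, the cluster $D_r$ is sparse and $N/2\leq|D_r|\leq(3N)^d$. As $N/L$ is much larger than $\log N$, one of these $r$ satisfies $|D_r|\leq\frac43|D_{r-bL}|$. Then at most a quarter of $D_r$ lies within distance $bL$ of the complement of $\Lambda_r(x)$. We apply Lemma~\ref{sparse} with $\nu=\lambda$, $\Omega=\Lambda_r(x)$ and $Z=\{x\}$, to the sparse subgraphs containing $x$, and sum over $r$ and $x$. This shows that a block fails to be fine with probability at most $CN^{d+1}e^{-c\eps^2N}$, which tends to $0$ with $\eps$.

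\emph{Step 2: a necessary condition for $\hat f_\Gamma\neq0$.} Call a block \emph{marked} if it is within distance $3N$ of $W_\Gamma\cup\{o\}$. Let $\mathcal B$ be the set of blocks that are marked or not fine. Fineness has a finite range of dependence, so by Step~1 all $*$-components of $\mathcal B$ are almost surely finite. Let $Q\in\Gamma$, and let $H$ be the $*$-component containing the block of $Q$. Let $\mathcal E$ be the infinite component of the complement of $H$. We claim that
\begin{equation}\label{vanish}
\text{if the block of $o$ lies in $\mathcal E$, then $\hat f_\Gamma=0$.}
\end{equation}
It suffices to prove that $f_{I'}=1$ implies $f_I=1$ whenever $Q\in I\subset\Gamma$ and $I'=I\setminus\{Q\}$.

Let $S$ be the set of blocks of $\mathcal E$ that are $*$-adjacent to $H$. These blocks are fine and unmarked, and $S$ is connected by \eqref{timar}. Hence the hubs of all boxes within distance $N$ of $S$ lie in one component $\cK$ of $G_I$. By fineness, $\cK$ also contains every vertex $v$ in a block of $S$ that is connected to $\partial\Lambda_N(v)$ by an open path. Let $\pi$ be an infinite self-avoiding path from $o$ in $G_{I'}$. We make two observations.

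First, every point of $\pi$ located in $S$ belongs to $\cK$. We only need to check this for a vertex $v$ whose cluster $C_v$ does not reach $\partial\Lambda_N(v)$. Then $\pi$ leaves $C_v$ along an edge to a hub. This edge is present in $G_I$, because $C_v$ is a cluster of both $\Omega_I$ and $\Omega_{I'}$. So $v\in\cK$.

Second, every edge of $G_{I'}$ located in $\mathcal E$ and missing from $G_I$ has both ends in $\cK$. Such an edge joins a vertex $x$ to the hub of its box, and the cluster of $x$ in $\Omega_I$ must contain a neighbour of $Q$. This cluster therefore visits a vertex $v$ in a block of $S$ and reaches $\partial\Lambda_N(v)$, so $x\in\cK$. The hub of the box of $x$ is joined to that of $v$ through the hubs of the boxes that the cluster visits. So it lies in $\cK$ too.

Now $\pi$ starts in $\mathcal E$, eventually stays there, and can only leave and re-enter $\mathcal E$ through $S$. By the two observations, all points of $\pi$ located in $\mathcal E$ are connected to $o$ in $G_I$. This proves \eqref{vanish}.

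\emph{Step 3: summation.} Let $|\Gamma|=k$. Let $t(\Gamma)$ be the least size of a $*$-connected set of blocks covering $W_\Gamma\cup\{o\}$. Suppose that $\hat f_\Gamma\neq0$, and let $n$ be the size of the union of the $*$-components of $\mathcal B$ that meet $W_\Gamma$. By \eqref{vanish}, each of these components meets both halves of the first coordinate axis of the lattice of blocks. Their union thus becomes $*$-connected after adding the first $n+1$ blocks of the positive half-axis. Hence $t(\Gamma)\leq2n+1$, and there are at most $C^n$ possibilities for the union. At least $n-Ck$ of its blocks are not fine. By Step~1, for any fixed $A$ and all small $\eps$,
\[
\PP_p(\hat f_\Gamma\neq0)\leq C_A^k\,e^{-At(\Gamma)}.
\]

By Lemma~\ref{good} and the finite range of dependence of goodness, all boxes of $\Gamma$ are bad with probability at most $e^{-cmk}$. Since $|\hat f_\Gamma|\leq2^k$, the Cauchy--Schwarz inequality gives $a_\Gamma^{1/2}\leq C_A^ke^{-cmk}e^{-At(\Gamma)/4}$. The number of $\Gamma$ with $|\Gamma|=k$ and $t(\Gamma)=t$ is at most $C^t(tN^d)^k/k!\leq(Ce)^tN^{dk}$. We choose $A$ large and sum over $t$. The lemma follows because $\log N=o(m)$.
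\end{proof}

\subsection{Extending the summands to the complex plane}

\begin{lemma}\label{complex}
There are $c_1\in(0,1)$ and $C_1$ such that every $g_\Gamma$ extends holomorphically to $D(p_c+4\eps,c_1\eps)$. On this disc
\[
|g_\Gamma|\leq e^{C_1m(|\Gamma|+1)}\qquad\text{and}\qquad|g_\emptyset|\leq C\eps.
\]
\end{lemma}

\begin{proof}
For the first bound it suffices to treat $\EE_pF$, where $I\subset\Gamma$ and
\[
F:=f_I\,\one\{\text{all boxes of $\Gamma$ are bad}\}.
\]
Let $W^+$ be the set of vertices within distance $ML$ of $W_\Gamma\cup\{o\}$, so that $\eps^3|W^+|\leq Cm(|\Gamma|+1)$. Let $\cA$ be the set of big clusters of $W^+$. Call $x\in\Omega_I$ a \emph{port} if $x=o$ or $x$ has a neighbour in $W_I$. Let $\cT$ be the set of finite, big, sparse clusters of $\Omega_I$ that contain a port.

We claim that $F$ is almost surely equal to a function of $(\cA,\cT)$ that does not depend on $p$. The badness of the boxes of $\Gamma$ is determined by $\cA$, so we only need to consider $f_I$. The cluster of a port $x$ in $\Omega_I$ is big if and only if its cluster in $\Omega_I\cap W^+$ is big, and otherwise it is contained in $W^+$. Thus $\cA$ determines which ports lie in big clusters of $\Omega_I$. By \eqref{infinite}, $\cT$ then determines which ports lie in clusters joined to a hub; call these ports \emph{wired}. The hubs form finitely many components among themselves, exactly one of which is infinite. The cluster of a wired port is joined to the component containing the hub of the port's box, and to no other.

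Form an auxiliary graph whose nodes are the members of $\cA$, the members of $\cT$ and the hub components. Join a member of $\cA$ to every member of $\cT$ that it meets, and to the hub component of every wired port that it contains. Each such link corresponds to a connection in $G_I$. Conversely, consider a portion of an open path that leads from $o$, or from a big cluster of $\Omega_I$, to the next big cluster of $\Omega_I$. It only uses $W_I$ and non-big clusters containing ports, so it lies in a single member of $\cA$. Finally, by \eqref{infinite}, an infinite component of $G_I$ contains the infinite hub component. Hence $f_I=1$ if and only if $o$ lies in a member of $\cA$ that is connected to the infinite hub component in the auxiliary graph. This proves the claim.

Set this function equal to $0$ on pairs that cannot occur. Inclusion-exclusion gives coefficients with $|\hat F(\cA',\cT')|\leq2^{|\cA'|+|\cT'|}$ such that
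\begin{equation}\label{mobius}
\EE_pF=\sum_{\cA',\cT'}\hat F(\cA',\cT')\,\PP_p(\cA'\subset\cA,\ \cT'\subset\cT),
\end{equation}
provided the series converges absolutely. Write $\|\cA'\|$ for the total number of vertices in the members of $\cA'$. Each event in \eqref{mobius} is empty or prescribes the states of at most $2d(\|\cA'\|+\|\cT'\|)$ edges. Replace $p$ by $z=x+iy\in D(p_c+4\eps,c_1\eps)$. By \eqref{kesten}, the sum of the absolute values of the terms is at most
\begin{equation}\label{majorant}
\EE_x\Big[3^{|\cA|+|\cT|}e^{\kappa(\|\cA\|+\|\cT\|)}\Big],\qquad\text{where }\kappa:=Cc_1^2\eps^2.
\end{equation}

Let $V$ be the union of the members of $\cT$ with at least $s$ vertices. Then
\[
|\cA|=\beta(W^+),\qquad|\cT|\leq\beta(\Omega_I\cap W^+),
\]
\[
\|\cA\|\leq s|\cA|+|\cL_s\cap W^+|,\qquad\|\cT\|\leq s|\cT|+|V|.
\]
We apply Lemma~\ref{sparse} with $\nu=\lambda$ and $\Omega=\Omega_I$, where $Z$ consists of $o$ and one vertex of each box of $\Gamma$. Here $n_\cC(H)\leq\beta(H\cap W^+)$, which is controlled by Lemma~\ref{count}. Also $|V\cap\Omega_I^\partial|\leq|\cL_s\cap\Omega_I^\partial|$, which is controlled by Lemma~\ref{density}. We obtain
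\[
\PP_x(|V|\geq u)\leq e^{Cm(|\Gamma|+1)-c\eps^2u}.
\]
Together with Lemmas~\ref{density} and~\ref{count} and H\"older's inequality, this bounds \eqref{majorant} by $e^{Cm(|\Gamma|+1)}$ when $c_1$ is small. The partial sums of \eqref{mobius} are thus uniformly bounded polynomials converging pointwise on the disc. Their limit is holomorphic by Vitali's theorem.

For $\Gamma=\emptyset$, \eqref{infinite} gives
\[
g_\emptyset(p)=\PP_p(|C_o|\geq s)-\PP_p(s\leq|C_o|<\infty,\ C_o\text{ is sparse}).
\]
Exploring $C_o$ one edge at a time writes the first event as a disjoint union of events prescribing $O(s)$ edges each. By \eqref{kesten} and (P2), its extension is at most $C\eps$ in modulus. The extension of the second probability is bounded by
\[
\EE_x\big[e^{\kappa|C_o|};\ s\leq|C_o|<\infty,\ C_o\text{ is sparse}\big].
\]
Apply Lemma~\ref{sparse} with $\Omega=\Z^d$ to the sparse subgraphs containing $o$. Now $\EE_x[2^{n_\cC(H)}-1]\leq\PP_x(|C_o|\geq s)\leq C\eps$. So $C_o$ is finite, sparse and of size at least $u\geq s$ with probability at most $C\eps e^{-c\eps^2u}$. The last expectation is therefore at most $C\eps$ when $c_1$ is small.
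\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\alpha\leq1/2$. By Lemma~\ref{real} we have $a_\Gamma\leq1$ for $\Gamma\neq\emptyset$. Lemmas~\ref{two}, \ref{real} and~\ref{complex} show that on $D(p_c+4\eps,c_\alpha c_1\eps)$,
\[
\sum_{\Gamma\neq\emptyset}\sup|g_\Gamma|\leq\sum_{k\geq1}e^{\alpha C_1m(k+1)}\sum_{|\Gamma|=k}a_\Gamma^{1/2}\leq\sum_{k\geq1}e^{(2\alpha C_1-c)mk}.
\]
For a small enough constant $\alpha$ the right-hand side is at most $e^{-cm}\leq\eps$. Thus $\sum_\Gamma g_\Gamma$ converges uniformly on this disc to a holomorphic function bounded by $C\eps$. By Lemma~\ref{expand} it agrees with $\theta$ on the real diameter.
\end{proof}

\section{Exponential tails}\label{sec:tails}

We now prove Lemmas~\ref{density}--\ref{good}, without using anything from the rest of Section~\ref{sec:theta}. In this section any dependence of constants on $\lambda$ is shown explicitly.

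\subsection{The density of big clusters}

\begin{proof}[Proof of Lemma~\ref{density}]
A finite tree of maximum degree $2d$ with at least $n$ vertices can be split into vertex-disjoint subtrees with between $n$ and $6dn$ vertices. To see this, root it, repeatedly remove a minimal full subtree with at least $n$ vertices, and attach the remainder to an adjacent piece. So $A\cap\cL_n$ can be covered by disjoint open trees of these sizes.

Mark each vertex of $A$ independently with probability $1/n$, and let $R$ be the number of trees containing a mark. A tree with $j$ vertices in $A$ contains a mark with probability at least $cj/n$. Hence the conditional expectation of $2^R$ given the configuration is at least $\exp(c|A\cap\cL_n|/n)$. On the other hand, $2^R$ is at most the number of sets $B$ of marked vertices for which the events $\{|C_x|\geq n\}$, $x\in B$, occur disjointly. By the BK inequality and (P2),
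\[
\EE\,2^R\leq\big(1+\PP_p(|C_o|\geq n)/n\big)^{|A|}\leq\exp(C|A|n^{-3/2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{count}]
Let $D_x$ be the cluster of $x$ in $H$, so that $\beta(H)=\sum_{x\in H}\one\{D_x\text{ is big}\}/|D_x|$. By (P2), clusters with at least $\sqrt\lambda s$ vertices contribute at most $C\eps^3/\sqrt\lambda$ to the expectation of each summand.

Next let $n$ be a power of $2$ with $L/2\leq n\leq\sqrt\lambda s$. Put
\[
\eta:=\max\{n^{-1/2},\eps\},\qquad p_-:=p_c-\eta,\qquad p_+:=2p-p_-.
\]
For a subgraph $D$ with fewer than $2n$ vertices, comparing the three monomials gives
\[
\PP_p(D_x=D)\leq e^{C\eta^2n}\,\PP_{p_-}(D_x=D)^{1/2}\,\PP_{p_+}(D_x=D)^{1/2}.
\]
We sum over $D$ using the Cauchy--Schwarz inequality, and apply (P3) at $p_-$ and (P2) at $p_+$. Since $\eta^2n\leq\sqrt\lambda$, $L^{-2}\leq\eta$ and $1/n\leq\eta^2$, we get
\[
\tfrac1n\,\PP_p\big(n\leq|D_x|<2n,\ \operatorname{diam}D_x\geq L\big)\leq C\eps^3(\eta/\eps)^3\exp\big(C\sqrt\lambda-c\lambda\sqrt{\eta/\eps}\big).
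\]
There are $O(\log\lambda)$ values of $n$ with $\eta=\eps$, and for the others $\eta/\eps$ runs through a geometric sequence. Summing over $n$ yields $\EE_p\beta(H)\leq\gamma_\lambda\eps^3|H|$ with $\gamma_\lambda\to0$, uniformly in $H$.

Given that $D$ is a cluster of $H$, the other clusters are those of percolation on $H\setminus D$. By induction, the $k$th factorial moment of $\beta(H)$ is at most $(\gamma_\lambda\eps^3|H|)^k$. The lemma follows on expanding $(1+(t-1))^{\beta(H)}$.
\end{proof}

We also need to know that large clusters are not too concentrated at smaller scales. Put
\[
\rho_r:=r^{-9/4}+(r\xi)^{-1}+\eps.
\]
Given $K$ and $\Theta$, call a point $a$ of a finite set $X$ \emph{regular} if $|X\cap\Lambda_r(a)|\leq K\rho_rr^d$ for every $r\in\{1,2,4,\dots\}$ with $r\leq\Theta\xi$. Summing over dyadic shells, we see that a regular point satisfies
\begin{equation}\label{regpot}
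U_X^{\nu\xi}(a)\leq CK\nu^2\qquad\text{for }1\leq\nu\leq\Theta/2.
\end{equation}
Given a finite set $Z$, call $X$ \emph{rooted} if it is contained in a set of at most $2|X|$ vertices each of whose components meets $Z$.

\begin{lemma}\label{regular}
There is $K=K(d)$ such that the following holds for all $\Theta\geq1$, $p\in J_0$ and $u\geq s$. The probability that $\cL_s$ contains a rooted set $X$ with $|X|\geq u$, more than a quarter of whose points are not regular, is at most $2^{|Z|}\eps\,e^{-c_\Theta\eps^2u}$.
\end{lemma}

\begin{proof}
Let $X$ be such a set and $n:=|X|$. The numbers $w_r:=r^{-1/2}+\min\{r/\xi,\xi/r\}$ have a bounded sum over the powers of $2$. So there is an $r\leq\Theta\xi$ at which at least $cw_rn$ points of $X$ violate regularity. Write $\rho=\rho_r$. Tile $\Z^d$ by cubes of side $r$, and enlarge each cube containing a violating point to the concentric cube of side $3r$. The enlarged cubes fall into $3^d$ classes of disjoint cubes. One class consists of $k$ cubes containing a total of $v$ points of $X$, where
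\begin{equation}\label{vk}
v\geq cw_rn\qquad\text{and}\qquad v\geq kK\rho r^d.
\end{equation}
We apply Lemma~\ref{density} with threshold $\max\{1,\rho^{-2}\}\leq s$. If $K$ is large, then $k$ given cubes contain at least $v$ points of $\cL_s$ with probability at most
\[
\exp(Ckr^d\rho^3-cv\rho^2)\leq\exp(-c_2v\rho^2).
\]

The cubes are determined by $k$ points of $X$. As $X$ is rooted, these points can be visited by walks that start at distinct points of $Z$ and have total length at most $4n$. Recording how many points each walk visits, and the successive displacements, shows that there are at most $2^{|Z|}(Cn/k)^{dk}$ choices. The function $k\log(Cn/k)$ is increasing for $k\leq n$. Since $d\geq7$, we have $\rho^3r^d\geq r^{1/4}$. So \eqref{vk} gives
\[
dk\log(Cn/k)\leq v\rho^2\cdot\frac{d\log(CKr^{d+1})}{Kr^{1/4}}\leq\frac{c_2}2v\rho^2
\]
for every $r$, if $K$ is large. Thus given values of $n,r,k,v$ contribute at most $2^{|Z|}\exp(-c_2v\rho^2/2)$.

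Finally, \eqref{vk} implies both $v\rho^2\geq c(\xi/r)\eps^2n$ and $v\rho^2\geq r^{1/4}$. Since $r\leq\Theta\xi$ and $n\geq s$, we get $v\rho^2\geq c_\Theta(\eps^2n+\xi^{1/8})$. Summing over $r$, over $k\leq v\leq n$ and over $n\geq u$ completes the proof.
\end{proof}

From now on $K$ is fixed as in this lemma.

\subsection{Exponential tail of sparse clusters}

Let $\Omega$ be finite, and let $\cG\subset\Omega$ be a set, possibly random, that is independent of the percolation. For $H\subset\Omega$, let $Y_q(H)$ be the union of the $q$-clusters of $H$ that meet $\cG$. The following is a version of the repulsion inequality of \cite{HutTrans,DERST} for several clusters at once.

\begin{lemma}\label{repulsion}
Let $q<p<1$. Let $\mathfrak F$ be a set of families $\cD$ of disjoint connected subgraphs of $\Omega$, and write $X=X(\cD)$ for the set of vertices covered by $\cD$. Let $E_H(\cD)$ be the event that all members of $\cD$ are clusters of $H$. Then
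\[
\sum_{\cD\in\mathfrak F}\PP_p(E_\Omega(\cD))\;\EE\Big[\one\{\cG\cap X=\emptyset\}\,e^{(p-q)\,e(X,Y_q(\Omega\setminus X))}\Big]\leq\max_{H\subset\Omega}\sum_{\cD\in\mathfrak F}\PP_p(E_H(\cD)).
\]
\end{lemma}

\begin{proof}
Condition on $\cG$, and let $Y\subset\Omega\setminus X$. Separating the factors contributed by the edges between $X$ and $Y$, we find that
\begin{multline*}
\PP(Y_q(\Omega)=Y)\,\PP_p(E_{\Omega\setminus Y}(\cD))\\
=\one\{\cG\cap X=\emptyset\}\,\PP(Y_q(\Omega\setminus X)=Y)\,\PP_p(E_\Omega(\cD))\Big(\frac{1-q}{1-p}\Big)^{e(X,Y)}.
\end{multline*}
Now use $(1-q)/(1-p)\geq e^{p-q}$, and sum over $\cD$ and $Y$.
\end{proof}

We first apply this with $\cG$ a ghost field of intensity $\eta^2$. Avoiding the ghosts costs $\eta^2$ per vertex of $X$. The next lemma shows that the gain from the exponential is of order $\eps\eta$ per vertex, which is larger when $\eta$ is a small multiple of $\eps$.

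\begin{lemma}\label{ghost}
There are $c_3,C_2>0$ such that the following holds for small $\eta$ and $\ell\geq C_2\eta^{-1/2}$. Let $\cG$ contain each vertex of $\Omega$ independently with probability $1-e^{-\eta^2}$. Let $X'\subset X\subset\Omega$, and suppose that $\Lambda_\ell(a)\subset\Omega$ for all $a\in X'$ and that $U^\ell_{X'}\leq K_1$ everywhere. Then
\[
\EE\,e\big(X,Y_{p_c}(\Omega\setminus X)\big)\geq c_3\eta|X'|/K_1-\eta^2|X|.
\]
\end{lemma}

\begin{proof}
Work at $p_c$, and let $D_g$ be the cluster of $g$ in $\Omega\setminus X$. A cluster $D$ with $|D|\leq\eta^{-2}$ meets $\cG$ with probability at least $\eta^2|D|/2$. Hence
\begin{equation}\label{flux}
\EE\,e\big(X,Y_{p_c}(\Omega\setminus X)\big)\geq\frac{\eta^2}2\sum_{g\in\Omega\setminus X}\EE\big[e(D_g,X);\ |D_g|\leq\eta^{-2}\big].
\end{equation}

For $a\in X'$ let $F_a$ be the event that $|C_a|\leq\eta^{-2}$ and $C_a$ does not reach distance $\ell$ from $a$. Suppose that $F_a$ occurs and $g\in C_a\setminus X$. Then $|D_g|\leq\eta^{-2}$. An open path from $g$ to $a$ leaves $D_g$ for the last time along an edge to some $x\in X\cap\Lambda_\ell(a)$, and then connects $x$ to $a$ outside $D_g$. Conditioning on $D_g$ and using (P1), we obtain
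\[
\sum_{a\in X'}\PP(F_a,\ g\in C_a)\leq CK_1\,\EE\big[e(D_g,X);\ |D_g|\leq\eta^{-2}\big].
\]
For $g\in X$ the left-hand side is at most $CK_1$, with the same constant.

By (P2) there is $c>0$ such that $c\eta^{-2}\leq|C_a|\leq\eta^{-2}$ with probability at least $\eta$. By (P3), $C_a$ reaches distance $\ell$ with probability at most $\eta/2$ if $C_2$ is large. So $\sum_g\PP(F_a,\,g\in C_a)=\EE[|C_a|;F_a]\geq c/\eta$. The sum in \eqref{flux} is therefore at least $c|X'|/(\eta K_1)-|X|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{sparse}]
Put $R:=\nu\xi$. We choose constants in the following order. Let $K_1:=C_3\nu^2$, where $C_3$ will be determined by \eqref{regpot} and \eqref{maxp} alone. Let $\eta:=c_3\eps/(24K_1)$. Let $b$ be an integer, independent of $\nu$, such that $\ell:=bR\geq C_2\eta^{-1/2}$. Let $\Theta:=4b\nu$.

The set $V$ is rooted and contained in $\cL_s$. By Lemma~\ref{regular} we may assume that at most a quarter of its points are not regular, which accounts for the term $2^{|Z|}\eps$. On the event in the statement, at least half of the points of $V$ are then regular and outside $\Omega^\partial$. Call these points \emph{usable}.

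Keep each of the clusters making up $V$ independently with probability $\sigma$, and let $X$ be the union of those kept. Let $X'$ be the set of usable $a\in X$ with $|X\cap\Lambda_{2\ell}(a)|\leq\eps R^d$. Let $a$ be usable, and condition on its cluster being kept. By regularity the other clusters contribute at most $C\sigma\eps\ell^d$ to the expectation of $|X\cap\Lambda_{2\ell}(a)|$. Its own cluster contributes at most $C\delta_0\eps\ell^d$. We choose $\sigma$ and $\delta_0$, depending only on $d$, so that the total is at most $\eps R^d/2$. By Markov's inequality $\EE|X'|\geq\sigma|V|/4$, while $\EE|X|=\sigma|V|$. So some outcome satisfies
\[
|X'|\geq|X|/8+\sigma|V|/8.
\]
For $a\in X'$, \eqref{regpot} gives $U^{2\ell}_{X'}(a)\leq U_V^R(a)+R^{2-d}\eps R^d\leq C\nu^2$, where $C$ does not depend on $b$. By \eqref{maxp}, $U^\ell_{X'}\leq K_1$ everywhere for a suitable $C_3$.

Let $\mathfrak F$ be the set of families $\cD\subset\cC$ of disjoint subgraphs such that $|X(\cD)|\geq\sigma u/8$, and $X(\cD)$ has a subset $X'$ of size at least $|X(\cD)|/8$ satisfying the hypotheses of Lemma~\ref{ghost}. We have shown that it remains to bound $\sum_{\cD\in\mathfrak F}\PP_p(E_\Omega(\cD))$. We may assume that $\Omega$ is finite: restrict to families inside $\Lambda_n$, replace $\Omega$ by $\Omega\cap\Lambda_{n+\ell}$, and let $n\to\infty$.

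Apply Lemma~\ref{repulsion} with $q=p_c$ and the ghost field of Lemma~\ref{ghost}. The event $\{\cG\cap X=\emptyset\}$ is independent of $Y_{p_c}(\Omega\setminus X)$. By Jensen's inequality and Lemma~\ref{ghost}, the expectation in Lemma~\ref{repulsion} is at least
\[
\exp\Big(-\eta^2|X|+\frac{c_3\eps\eta}{8K_1}|X|-\eps\eta^2|X|\Big)\geq\exp(\eta^2|X|)\geq\exp(\eta^2\sigma u/8).
\]
The right-hand side in Lemma~\ref{repulsion} is at most $\sup_H\EE_p[2^{n_\cC(H)}-1]$. As $\eta=c\eps/\nu^2$, the proof is complete.
\end{proof}

\subsection{The probability of a bad box}

We begin with condition (i) in the definition of a good box.

\begin{lemma}\label{lower}
There is $c_0>0$, independent of $\lambda$, such that for $p\in J_0$ we have $\theta(p)\geq8c_0\eps$ and
\[
\PP_p\big(|Q\cap\cL_{\sqrt\lambda s}|<c_0\eps|Q|\big)\leq e^{-c_\lambda m}.
\]
\end{lemma}

\begin{proof}
The first inequality defines $c_0$, by (P2). Let $h:=\alpha\eps^2$, where $\alpha\leq1$ will be chosen in terms of $\lambda$. Colour each vertex of $\Z^d$ blue with probability $1-e^{-h}$, and each vertex of $Q$ red with probability $1-e^{-r}$, all independently. Let $\mu$ be the probability that $o$ is connected to a blue vertex. By (P2), $\theta(p)\leq\mu\leq C\eps$.

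Let $B$ be the number of vertices of $Q$ connected to a blue vertex, and let $X$ be the union of the clusters of the red vertices. The probability that no red vertex is connected to a blue one is
\[
e^{-\varphi(r)}:=\EE e^{-rB}=\EE e^{-h|X|}.
\]
Let $\tilde\EE$ denote expectation conditioned on this event. Then $\varphi'(r)=\tilde\EE B$. Also $1\geq\tilde\EE e^{h|X|-\varphi(r)}$, so $h\tilde\EE|X|\leq\varphi(r)$ by Jensen's inequality.

Under the conditioning, and given $X$, the edges and blue colours outside $X$ have their original law. Fix a finite set $X$, and let $D_x$ be the cluster of $x\notin X$ in $\Z^d\setminus X$. Conditioning on $D_x$ shows that deleting $X$ reduces the probability that $x$ is connected to a blue vertex by at most $\mu\,\EE[e(D_x,X)e^{-h|D_x|}]$. Moreover,
\[
\sum_{x\notin X}\EE\big[e(D_x,X)e^{-h|D_x|}\big]\leq2d|X|\max_{y\notin X}\EE\big[|D_y|e^{-h|D_y|}\big]\leq2d|X|\mu/h.
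\]
The vertices of $X$ itself account for a further loss of at most $\mu|X|\leq\mu^2|X|/h$. Therefore
\[
\varphi'\geq\mu|Q|-A\varphi,\qquad\text{where }A:=3d\mu^2/h^2.
\]
Since $\varphi(0)=0$, this gives $\varphi(1/A)\geq\mu|Q|/(2A)$.

Let $\bar B:=\sum_{x\in Q}(1-e^{-h|C_x|})$ be the conditional expectation of $B$ given the edges. By Jensen's inequality $\EE e^{-\bar B/A}\leq e^{-\varphi(1/A)}$. Hence
\[
\PP(\bar B\leq\mu|Q|/4)\leq e^{-\mu|Q|/4A}\leq e^{-c\alpha^2m}.
\]
On the other hand, with $n$ ranging over the powers of $2$ below $s$,
\[
\bar B\leq|Q\cap\cL_{\sqrt\lambda s}|+h\sqrt\lambda s\,|Q\cap\cL_s|+2h\sum_nn\,|Q\cap\cL_n|.
\]
By Lemma~\ref{density}, except with probability $e^{-cm}$, we have $|Q\cap\cL_n|\leq Cn^{-1/2}|Q|$ for all these $n$ and for $n=s$. The last two terms are then at most $C\alpha\sqrt\lambda\,\eps|Q|$, which is less than $\mu|Q|/8$ for a suitable $\alpha$. This leaves $|Q\cap\cL_{\sqrt\lambda s}|\geq\mu|Q|/8\geq c_0\eps|Q|$.
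\end{proof}

Next we prove uniqueness. Put $p_0:=p_c+\eps$ and $p_1:=p_c+2\eps$. Call a cluster of $Q^{(2)}$ \emph{massive} if it has at least $\delta_0\eps\xi^d$ vertices.

\begin{lemma}\label{unique}
Let $p\in J$. Except with probability $e^{-c_\lambda m}$, any massive $p$-cluster and any massive $p_0$-cluster of $Q^{(2)}$ lie in the same $p$-cluster of $Q^{(M)}$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\lambda$. Let $\Omega:=Q^{(M)}$. Call $X\subset\Omega$ \emph{thick} if it contains a set $X'\subset Q^{(2)}$ with $|X'|\geq\delta_0\eps\xi^d/2$ and $U^\infty_{X'}\leq C_4$ everywhere. We apply Lemma~\ref{regular} with $\Theta=10\lambda$ and $Z$ a vertex of $Q$, together with \eqref{regpot} and \eqref{maxp}. For a suitable $C_4$ this shows that, except with probability $e^{-cm}$, all massive clusters at both parameters are thick. By Lemma~\ref{density} we may also assume that every thick $p_0$-cluster of $\Omega$ has at most $C_5\eps\xi^d$ vertices.

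Since $\log|\Omega|=o(m)$, it suffices to fix $x,g\in\Omega$ and bound the probability that the $p$-cluster $X$ of $x$ in $\Omega$ is thick, that $g\notin X$, and that the $p_0$-cluster $Y$ of $g$ in $\Omega$ is thick with $|Y|\leq C_5\eps\xi^d$. With $\cG=\{g\}$ we have $Y=Y_{p_0}(\Omega\setminus X)$ on this event. So its probability is
\begin{equation}\label{pi}
\sum_X\PP_p(X\text{ is the cluster of $x$ in }\Omega)\,\pi(X),
\end{equation}
where $X$ is thick and avoids $g$, and $\pi(X)$ is the probability that $Y_{p_0}(\Omega\setminus X)$ is thick and of size at most $C_5\eps\xi^d$. We will show that for all such $X$ and $Y$,
\begin{equation}\label{touch}
\EE\big[e\big(X,Y_{p_1}(\Omega\setminus X)\big)\ \big|\ Y_{p_0}(\Omega\setminus X)=Y\big]\geq cm/\eps.
\end{equation}
This suffices. Apply Lemma~\ref{repulsion} with $q=p_1$ to the families consisting of one such $X$. The right-hand side there is at most $1$. By \eqref{touch} and Jensen's inequality, the expectation there is at least $\pi(X)e^{cm}$. So \eqref{pi} is at most $e^{-cm}$.

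To prove \eqref{touch}, let $D$ range over the $p_c$-clusters of $\Omega\setminus(X\cup Y)$. Their law is not affected by the conditioning. Each edge from $D$ to $Y$ is $p_1$-open with conditional probability at least $\eps$, independently. If $e(D,Y)\leq A/\eps$, then one of these edges is $p_1$-open with probability at least $\eps\, e(D,Y)/(1+A)$. So for any $A>0$ the left-hand side of \eqref{touch} is at least $\eps\Sigma/(1+A)$, where
\[
\Sigma:=e(X,Y)+\EE\sum_De(D,X)\,e(D,Y)\,\one\{e(D,Y)\leq A/\eps\}.
\]

We bound $\Sigma$ from below using unconditioned critical percolation on all of $\Omega$. Let $X'\subset X$ and $Y'\subset Y$ be as in the definition of thickness, and let $Y^+$ be the set of vertices with a neighbour in $Y$. For $a\in X'$ and $a'\in Y'$, let $F_{a,a'}$ be the event that the cluster of $a$ in $\Omega$ contains $a'$ and has at most $A/(2d\eps)$ vertices in $Y^+$.

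On $F_{a,a'}$, contract each cluster $D$ of $\Omega\setminus(X\cup Y)$ to a point, and take a self-avoiding open path from $a$ to $a'$ in the resulting graph. When it first enters $Y$, it does so from $X$, either directly or through a single contracted cluster $D$. In the latter case $e(D,Y)\leq A/\eps$. The portions of the path before and after this step give disjoint open connections that avoid $D$. Conditioning on $D$, and using the BK inequality, (P1) and the bounds on the potentials, we obtain
\[
\sum_{a,a'}\PP_{p_c}(F_{a,a'})\leq C\Sigma.
\]

On the other hand, Markov's inequality and the BK inequality give
\[
\PP_{p_c}(F_{a,a'})\geq\PP_{p_c}(a\lr a'\text{ in }\Omega)-\frac{2d\eps}A\sum_{w\in Y^+}\sum_{v\in\Omega}\tau(a,v)\tau(a',v)\tau(v,w).
\]
The first term is at least $c\xi^{2-d}$, by (P1) and the choice of $M$. We sum over $a$ and $a'$, using the bounds on the potentials and $\sum_{v\in\Omega}\tau(v,w)\leq C\xi^2$. This yields
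\[
\sum_{a,a'}\PP_{p_c}(F_{a,a'})\geq c(\eps\xi^d)^2\xi^{2-d}-\frac{C\eps}A\cdot\eps\xi^d\cdot\xi^2=\Big(c-\frac CA\Big)\eps^2\xi^{d+2}.
\]
For a large constant $A$ we get $\Sigma\geq c\eps\xi^d=cm/\eps^2$, which proves \eqref{touch}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{good}]
Let $\delta:=\min\{\delta_0,c_0/2\}$, which does not depend on $\lambda$. Then $\theta(p)>\delta\eps$, and condition (i) holds except with probability $e^{-c_\lambda m}$, by Lemma~\ref{lower}. We claim that if $\lambda$ is large, then at each parameter in $J_0$, except with probability $e^{-cm}$,
\begin{equation}\label{rest}
\parbox{0.85\textwidth}{the big clusters of $Q^{(2)}$ that are not massive have fewer than $\delta\eps|Q|$ vertices in total.}
\end{equation}

Those with fewer than $s$ vertices contribute at most $s\beta(Q^{(2)})$. By Lemma~\ref{count} this is less than $\delta\eps|Q|/2$, except with probability $\exp((C\gamma_\lambda-c\delta)\eps^3|Q|)$.

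Let $V$ be the union of the others. We use Lemma~\ref{sparse} with $\nu=1$, $\Omega=Q^{(2)}$ and $Z$ a vertex of $Q$. Here $|\Omega^\partial|\leq C|Q|/\lambda$. So by Lemma~\ref{density} we have $|V\cap\Omega^\partial|\leq\delta\eps|Q|/8$, except with probability $\exp((C/\lambda-c\delta)\eps^3|Q|)$. Since $n_\cC(H)\leq\beta(H)$, Lemmas~\ref{sparse} and~\ref{count} show that this inequality and $|V|\geq\delta\eps|Q|/2$ both hold with probability at most $3\exp((C\gamma_\lambda-c\delta)\eps^3|Q|)$. None of the constants $c,C$ here depends on $\lambda$, so \eqref{rest} follows when $\lambda$ is large. We fix such a $\lambda$.

Every big vertex of $Q^{(1)}$ lies in a big cluster of $Q^{(2)}$. Hence Lemma~\ref{lower} and \eqref{rest} at the parameter $p_0$ show that a massive $p_0$-cluster exists. By Lemma~\ref{unique}, all massive $p$-clusters then lie in one $p$-cluster of $Q^{(M)}$. By \eqref{rest} at the parameter $p$, this cluster satisfies (ii). Each of these statements fails with probability at most $e^{-cm}$.
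\end{proof}

\section{The derivatives of $\theta$}

\begin{corollary}\label{deriv}
Let $d\geq11$. There are $c,C>0$ such that for all $p\in(p_c,1]$ and $k\geq1$,
\[
|\theta^{(k)}(p)|\leq C^kk!\,(p-p_c)^{1-k},
\]
and $|\theta(z)-\theta(p)|\leq\theta(p)/2$ for $z\in D(p,c(p-p_c))$. In particular, $\theta$ is Lipschitz on $[0,1]$, and its extension has no zeros in a sector with apex $p_c$.
\end{corollary}

\begin{proof}
The first bound follows from Theorem~\ref{main} and Cauchy's estimates. Summing the Taylor series gives $|\theta(z)-\theta(p)|\leq C|z-p|$ on a smaller disc. Since $\theta(p)\geq c(p-p_c)$, the second bound follows after shrinking the disc again. Finally, $\theta'$ is bounded on $(p_c,1]$, and $\theta(p)\leq C(p-p_c)$ there, so $\theta$ is Lipschitz on $[0,1]$.
\end{proof}

Both the radius and the bound in Theorem~\ref{main} are optimal up to constants, because $r(p)\leq p-p_c$ and $\theta(p)\geq c(p-p_c)$. We have not determined the best opening angle of the sector. Nor do we decide whether the restriction of $\theta$ to $(p_c,1]$ can be continued analytically through $p_c$ as a different function, as happens on regular trees.

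\end{document}
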